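\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\XD}{X_{\mathrm{DP}}}
\newcommand{\XT}{X_{\mathrm{tr}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Periodic peakon lattices and almost periodicity]{Gram transformations of periodic peakon lattices and almost periodicity for the Degasperis--Procesi equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
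In this article, we study the Degasperis--Procesi equation on a circle. We prove that every solution whose momentum is a non-negative measure is almost periodic in time, and that a solution with $N$ positive peakons is quasi-periodic with at most $N$ frequencies. No smallness, smoothness or genericity is assumed. The Floquet solutions of the periodic cubic string carry a Cauchy-type pairing with rank one increments, whose Gram transformations produce a closed isospectral orbit for each open gap. In a weak norm, the $j$-th orbit has length $O(j^{-2})$ uniformly in $N$, and this allows the passage to general measures.
\end{abstract}

\maketitle

\section{Introduction}
The Degasperis--Procesi (DP) equation
\begin{align*}
m_t+um_x+3u_xm=0,\qquad m=u-u_{xx},
\end{align*}
was found by a test of asymptotic integrability \cite{DP}, and its Lax pair and peakon solutions were given in \cite{DHH}. On the line, the motion of peakons was determined in \cite{LS} through the inverse problem for the cubic string
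\begin{align}\label{string}
\psi'-\psi'''=zm\psi,
\end{align}
and that work led to the Cauchy bi-orthogonal polynomials \cite{BGS}. On the circle $\T=\R/L\Z$, the weak form
\begin{align}\label{dp}
u_t+\p_x\Big(\tfrac12u^2+\tfrac32(1-\p_x^2)^{-1}u^2\Big)=0
\end{align}
has a unique global solution when the initial momentum $m$ is a non-negative measure \cite{Yin}. Without a sign condition, waves can break and shocks can appear \cite{ELY}. As far as we know, the long time behaviour of these global solutions has remained open, even for finitely many peakons.

Our work has two motivations. The first is the theory of equations with a second order spectral problem. Periodic solutions of the KdV equation are almost periodic in time \cite{MT}. The Camassa--Holm equation on the circle was integrated by Constantin and McKean \cite{CM}, and its periodic peakons were treated in \cite{BSS,EK}. These works rest on self-adjointness and hyperelliptic curves, and neither is available for \eqref{string}. The periodic inverse theory of third order operators in \cite{McK,BK} concerns small coefficients. For the DP equation itself, the closest results are the theta function solutions built from a given curve in \cite{HZFQ}, the Sobolev bounds for small solutions in \cite{FGPa}, and the small amplitude quasi-periodic solutions of \cite{FGPr}. None of them describes the evolution of arbitrary data.

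The second motivation is an idea in the work of Chang, Li, Tsujimoto and Yu \cite{CLTY} on generalised Cauchy bi-orthogonal polynomials. They use an evolution that cancels the denominator of the Cauchy kernel $1/(x+y)$. The moment matrix then changes by rank one, and its Gram determinants solve an integrable lattice. We apply this mechanism to Floquet solutions of \eqref{string} in place of polynomials, with the step from one peakon to the next as the evolution. The resulting transformations depend meromorphically on a point of the spectral curve, so they return to the identity when the point travels round a real oval.

The outcome is that every solution of \eqref{dp} with non-negative momentum has the form
\begin{align*}
u(x,t)=U(x-\nu_0t;\,\nu_1t,\nu_2t,\dots),
\end{align*}
where $U$ is continuous on an infinite-dimensional torus, with a modulus of continuity that depends only on the period and the total momentum. In particular, $u$ is almost periodic in time. The precise statement is Theorem \ref{main}.

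Several ingredients have classical models. The commuting flows are of the type studied in \cite{RS}, and the transformations are dressings in the sense of \cite{ZS}. Explicit isospectral transformations of Hill's equation were given in \cite{FIT}. The real structure of our curve parallels that of the Harnack curves in \cite{KO}, and the conformal map in Section \ref{est} is an analogue of the one in \cite{MO}. We prove what we need of these directly.

Section \ref{spec} describes the spectral curve of a periodic peakon configuration and proves an estimate that is uniform in the number of peakons. Section \ref{time} constructs the flows and their closed orbits and derives the main theorem. Section \ref{end} contains some remarks.

\section{The periodic cubic string and its spectral curve}\label{spec}
Throughout, $M=\int_\T m>0$ is the total momentum, and $C,c$ are positive constants that depend only on $L$ and $M$.

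\subsection{Recurrence relation and Cauchy pairing}
Let $\mathcal P_N$ be the $2N$-dimensional manifold of configurations
\begin{align*}
m=\sum_{k\in\Z}m_k\delta_{x_k},\qquad x_k<x_{k+1},\quad m_k>0,\quad x_{k+N}=x_k+L,\quad m_{k+N}=m_k.
\end{align*}
The periodic function $u=(1-\p_x^2)^{-1}m$ solves \eqref{dp} when \cite{DHH}
\begin{align}\label{ode}
\dot x_k=u(x_k),\qquad \dot m_k=-2m_k\overline{u_x}(x_k),
\end{align}
where the bar is the mean of the two one-sided limits. We call this vector field $\XD$. The translation field $\dot x_k=1$, $\dot m_k=0$ is called $\XT$.

Between the masses, a solution of \eqref{string} belongs to $\mathcal V=\mathrm{span}_\C\{e^x,1,e^{-x}\}$. On this space,
\begin{align*}
\la f,g\ra=f''g-f'g'+fg''-fg
\end{align*}
is independent of $x$ and defines a non-degenerate symmetric bilinear form, with $\la e^x,e^{-x}\ra=2$ and $\la1,1\ra=-1$. We write $\dagger$ for the adjoint and $(a\otimes b)f=a\la b,f\ra$. The function $n_y(x)=\cosh(x-y)-1$ satisfies $\la n_y,f\ra=f(y)$, so it is a null vector. The shift $(Sf)(x)=f(x+L)$ is an isometry.

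Let $a_k\in\mathcal V$ be the restriction of $\psi$ to $(x_k,x_{k+1})$. Since $\psi''$ jumps by $-zm_k\psi(x_k)$ at $x_k$, equation \eqref{string} becomes the recurrence
\begin{align}\label{rec}
a_k=T_k(z)a_{k-1},\qquad T_k(z)=1-zR_k,\qquad R_k=v_k\otimes v_k,
\end{align}
with $v_k=\sqrt{m_k}\,n_{x_k}$. More generally, a \emph{chain} is any sequence $R=(v_k\otimes v_k)$ with null vectors $v_k\in\mathcal V$ and $SR_{k+N}S^{-1}=R_k$. We identify a configuration with its chain.

For every chain, $T_k(-z)^\dagger=T_k(z)^{-1}$. The monodromy operators
\begin{align*}
\Phi_k(z)=S\,T_{k+N}(z)\cdots T_{k+1}(z)
\end{align*}
are conjugate to one another and satisfy $\Phi_k(-z)^\dagger=\Phi_k(z)^{-1}$. With $D(z)=\tr\Phi_k(z)$, their eigenvalues $w$ solve
\begin{align}\label{curve}
w^3-D(z)w^2+D(-z)w-1=0.
\end{align}
This curve has the involution $\sigma(z,w)=(-z,1/w)$. A \emph{Floquet solution} at $P=(z,w)$ is a non-zero solution $a_k(P)$ of \eqref{rec} with $Sa_{k+N}=wa_k$. If $w$ is a simple eigenvalue, the spectral projectors $\Pi_k(P)$ of $\Phi_k(z)$ satisfy
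\begin{align}\label{proj}
\Pi_kT_k(z)=T_k(z)\Pi_{k-1},\qquad S\Pi_{k+N}S^{-1}=\Pi_k,\qquad \Pi_k(\sigma P)=\Pi_k(P)^\dagger.
\end{align}
The following identity takes the place of the rank one shift in \cite{CLTY}.

\begin{proposition}\label{rankone}
Put $\psi_k(P)=\la v_k,a_k(P)\ra$. For $z_P+z_Q\ne0$, the pairing
\begin{align*}
K_k(P,Q)=\frac{\la a_k(P),a_k(Q)\ra}{z_P+z_Q}
\end{align*}
satisfies $K_k(P,Q)-K_{k-1}(P,Q)=-\psi_k(P)\psi_k(Q)$.
\end{proposition}
\begin{proof}
As $v_k$ is null, $\psi_k=\la v_k,a_{k-1}\ra$ and $a_k=a_{k-1}-z\psi_kv_k$. The numerator therefore changes by $-(z_P+z_Q)\psi_k(P)\psi_k(Q)$.
\end{proof}

For the rest of this section, $R\in\mathcal P_N$. Expanding the product gives
\begin{align}\label{trace}
D(z)=2\cosh L+1-(\cosh L-1)Mz+\dots+(-z)^N\prod_{k=1}^Nm_k\big(\cosh(x_{k+1}-x_k)-1\big).
\end{align}
For $N=1$, the last two displayed terms are one and the same. The coefficient of $z^N$ in $\Phi_k(z)$ is a non-zero multiple of $n_{x_k}\otimes n_{x_{k+1}}$, and so has non-zero trace.

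\subsection{Bands, gaps and ovals}
Positivity of the masses makes up for the lack of self-adjointness.

\begin{proposition}\label{dom}
For $z\notin[0,\infty)$, the monodromy has a simple eigenvalue $w_1(z)$ of strictly largest modulus. The corresponding Floquet solution $\psi$ has no real zeros. If $z<0$ then $w_1>0$, and if $\im z<0$ then $\im(\psi'/\psi)>0$. For all $z\in\C$, every eigenvalue satisfies
\begin{align}\label{growth}
\log|w|\le L+(L+M)|z|^{1/3}.
\end{align}
\end{proposition}
\begin{proof}
Use the coordinates $\Psi=(\psi,\psi'+\psi,\psi''+\psi')$, taken at $y+0$ for any $y\in\R$. They obey
\begin{align*}
\Psi_1'=-\Psi_1+\Psi_2,\qquad \Psi_2'=\Psi_3,\qquad \Psi_3'=\Psi_3-zm\Psi_1.
\end{align*}
Estimating this system in the norm $\max_i|z|^{-i/3}|\Psi_i|$ gives \eqref{growth}.

Set $\Psi_4=-z\Psi_1$, and call a replacement $\Psi_i\mapsto\Psi_i+a\Psi_{i+1}$ with $a>0$ a \emph{step} of type $i$. Crossing a mass is a step of type $3$. Between masses, $e^x\psi$ is a quadratic polynomial in $e^x$, and the $\Psi_i$ are positive multiples of its successive derivatives. Taylor's formula over an increment $b>0$ is the product of steps of types $1,2,1$ with coefficients $b/2,b,b/2$. Hence the monodromy is a product of positive diagonal matrices and of steps, in which all three types occur. If $z<0$, some power of it has positive entries and the Perron--Frobenius theorem applies.

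Now let $\beta=\arg(-z)\in(0,\pi)$. Let $\overline{\mathcal C}$ be the set of non-zero vectors that can be written as $\Psi_i=r_ie^{\mathrm i\alpha_i}$ with $r_i\ge0$ and
\begin{align*}
\alpha_1\le\alpha_2\le\alpha_3\le\alpha_4:=\alpha_1+\beta.
\end{align*}
Let $\mathcal C$ be the subset where all these inequalities are strict and all $r_i>0$. A step of type $i$ moves $\alpha_i$ within $[\alpha_i,\alpha_{i+1}]$, so it preserves $\overline{\mathcal C}$. Since $\beta<\pi$, it makes $\Psi_i$ non-zero whenever $\Psi_i$ or $\Psi_{i+1}$ was non-zero. Once all components are non-zero, a step destroys no strict inequality. If moreover $\alpha_i<\alpha_{i+1}$, it makes the cyclically preceding inequality strict. At least one inequality is strict because $\beta>0$. Thus a fixed power of the monodromy maps $\overline{\mathcal C}$ into $\mathcal C$.

On $\overline{\mathcal C}$ we have $\Psi_1+\Psi_2+\Psi_3\neq0$. The projectivisation of $\mathcal C$ is therefore a bounded domain in $\C^2$, which this power maps into a compact subset of itself. By the Earle--Hamilton theorem \cite{EH}, such a holomorphic map has a fixed point to which its iterates converge locally uniformly. The derivative there has spectral radius less than $1$. So the fixed point is an eigenvector in $\mathcal C$ whose eigenvalue is simple and strictly dominant. Since $\Psi_2/\Psi_1=1+\psi'/\psi$, this proves the case $\im z<0$. The case $\im z>0$ follows by conjugation.
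\end{proof}

By symmetry, $w_3(z)=1/w_1(-z)$ is a simple eigenvalue of strictly smallest modulus for $z\notin(-\infty,0]$. The remaining eigenvalue is $w_2=1/(w_1w_3)$. Let $q=\log w_1$ be the branch on $\C\setminus[0,\infty)$ that is real for $z<0$, and put $\vartheta=|\im q|$.

\begin{proposition}\label{bands}
The set $E$ on which the two largest eigenvalues have equal modulus is a union of $N$ compact intervals in $(0,\infty)$ with disjoint interiors, called bands. Number the gaps $0,\dots,N$ from left to right in $(0,\infty)$, and call a gap closed if the two adjacent bands touch. Then the following hold.
\begin{enumerate}
\item There is a positive measure $\mu$ of mass $N$ on $E$ with
\begin{align}\label{thouless}
q(z)=L+\int\log(1-z/\lambda)\,d\mu(\lambda).
\end{align}
The function $\vartheta$ extends continuously to $\C$. It vanishes on $(-\infty,0]$ and equals $\pi j$ on the $j$-th gap.
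\item The two largest eigenvalues have square root branching at the ends of the components of $E$. At a closed gap, they and their projectors continue analytically.
\item Let $y\in\R$ and $1\le j\le N-1$. At some point $z$ in the closure of the $j$-th gap, a Floquet solution with multiplier other than $w_3(z)$ vanishes at $y$.
\end{enumerate}
\end{proposition}
\begin{proof}
The function $\Delta=\frac12(D-w_3)w_3^{1/2}$ is holomorphic off $(-\infty,0]$ and real on $(0,\infty)$. The eigenvalues other than $w_3$ are $w_3^{-1/2}(\Delta\pm\sqrt{\Delta^2-1})$. They have equal modulus exactly when $\Delta\in[-1,1]$, and by Proposition \ref{dom} this forces $z$ to be real. The local form of a holomorphic map then shows that $\Delta'\ne0$ wherever $\Delta\in(-1,1)$. It also shows that a zero of $\Delta^2-1$ is either simple and an end of a component of $E$, or double and interior to $E$. There is a strictly dominant eigenvalue near $0$ and near $\infty$. Hence $E$ is a finite union of bands, each mapped by $\Delta$ bijectively onto $[-1,1]$.

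The logarithm of the spectral radius is continuous and subharmonic on $\C$, harmonic off $E$, and equal to $N\log|z|+O(1)$ at infinity. Its Riesz representation gives \eqref{thouless}. Thus $\vartheta(\lambda)=\pi\mu((0,\lambda))$ for $\lambda>0$. On $E$ we have $\Delta=\cos\vartheta$, so $\vartheta$ increases by $\pi$ across each band. Therefore there are $N$ bands, and (1) holds.

Fix $y\in[x_k,x_{k+1})$. For $z$ near the positive axis, the invariant plane of $\Phi_k(z)$ complementary to the $w_3$-eigenvector is the orthogonal complement of the dominant eigenvector at $-z$. That eigenvector does not vanish at $y$, so the plane does not contain $n_y$. Hence $(\Psi_1,\Psi_2)$, taken at $y$, are coordinates on the plane. Let $B(z)$ be the $2\times2$ matrix of $\Phi_k(z)$ in these coordinates. It is analytic, and real for $z>0$.

Inside a band, $w_1(\lambda-\mathrm i0)=|w_1|e^{\mathrm i\vartheta}$ is not real. Its eigenvector is $(1,r)$ with $r$ not real, and $\im r>0$ by Proposition \ref{dom}. From
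\begin{align*}
w_1=B_{11}+B_{12}r=B_{21}r^{-1}+B_{22}
\end{align*}
we see that $B_{12}$ and $-B_{21}$ have the sign of $\sin\vartheta$. This sign alternates from band to band, so each of $B_{12},B_{21}$ vanishes in the closure of the $j$-th gap. At a zero of $B_{12}$ the vector $(0,1)$ is an eigenvector, which proves (3). At a closed gap both entries vanish and the eigenvalues agree, so $B$ is scalar. Then $(B-\frac12\tr B)/\sqrt{\Delta^2-1}$ is holomorphic there, and (2) follows.
\end{proof}

Let $\Sigma$ be the compact Riemann surface of \eqref{curve}. It has three sheets carrying $w_1,w_2,w_3$. The first is glued to the second across $E$, and the second to the third across $-E$. We write $0_i,\infty_i$ for the points over $0,\infty$ on sheet $i$. By Proposition \ref{bands}, the projectors are meromorphic on $\Sigma$, and $\Pi_k\,dz$ is holomorphic wherever $z$ is finite. They are also regular at the points $\infty_i$, and
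\begin{align}\label{values}
\Pi_k(0_1)=\tfrac12e^x\otimes e^{-x},\qquad \Pi_k(0_2)=-1\otimes1,\qquad
\Pi_k(\infty_1)=\frac{n_{x_k}\otimes n_{x_{k+1}}}{\la n_{x_k},n_{x_{k+1}}\ra}.
\end{align}
The values on the third sheet are the adjoints of those on the first, and the three projectors sum to the identity.

Let $\Omega\subset\Sigma$ be the domain made of the lower half-plane of sheet $1$, the upper half-plane of sheet $2$ and the lower half-plane of sheet $3$, joined across the interiors of $E$ and $-E$. In the variable $\zeta=\log(-z)$, it is the strip $0<\im\zeta<3\pi$ slit along the gaps on the lines $\im\zeta=\pi,2\pi$. In particular, $\Omega$ is planar. Its boundary is the real locus of $\Sigma$ and consists of analytic closed curves. Each open gap with $1\le j\le N-1$ contributes an oval $\gamma_j$ lying over it, together with the oval $\sigma\gamma_j$. The one remaining curve $\gamma_0$ passes through the six points $0_i,\infty_i$.

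\subsection{A uniform estimate on the ovals}\label{est}
Define the $L$-periodic function
\begin{align*}
\rho(y,P)=\la n_y,\Pi_k(P)n_y\ra,\qquad y\in[x_k,x_{k+1}).
\end{align*}
It satisfies $\rho(y,\sigma P)=\rho(y,P)$.

\begin{proposition}\label{key}
For every configuration, every $y$ and every open gap with $1\le j\le N-1$,
\begin{align*}
\Big|\oint_{\gamma_j}\rho(y,P)\frac{dz}{z^2}\Big|\le\frac{C}{j^2}.
\end{align*}
The constant does not depend on $N$.
\end{proposition}
\begin{proof}
\emph{A bounded harmonic function.} The differential $\eta=\rho\,dz/z$ is real along $\p\Omega$. It is holomorphic except for at most simple poles at the six points on $\gamma_0$. Since $\Omega$ is planar, its periods in $\Omega$ are real. Hence $h=\im\int\eta$ is a single-valued bounded harmonic function, constant on each oval and on each of the six arcs of $\gamma_0$. The jumps between the arcs have size $\pi|\rho|$. By \eqref{values}, $\rho$ takes the values $\frac12,-1,\frac12$ at the points $0_i$ and the values $\rho_\infty,-2\rho_\infty,\rho_\infty$ at the points $\infty_i$, where
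\begin{align*}
0\le\rho_\infty=\frac{(\cosh(y-x_k)-1)(\cosh(x_{k+1}-y)-1)}{\cosh(x_{k+1}-x_k)-1}\le\cosh L-1.
\end{align*}

The differential $\eta$ has a zero on every oval. Indeed, at the point of $\gamma_j$ given by Proposition \ref{bands}(3), the range of $\Pi_k\,dz$ lies in the eigenspace, which is spanned by a function vanishing at $y$. (The eigenspace is a line at a branch point too, as $\Delta^2-1$ has a simple zero there.) The ovals $\sigma\gamma_j$ follow by symmetry. If $h$ attained its supremum or infimum on an oval, Hopf's lemma would make its normal derivative non-zero along the whole oval. This is impossible, so the extreme values are taken on $\gamma_0$ and
\begin{align}\label{osc}
\sup h-\inf h\le H:=4\pi\cosh L.
\end{align}

\emph{Reduction to a Dirichlet integral.} Put
\begin{align*}
f(z)=\max\Big\{0,\,1-\tfrac2\pi|\vartheta(z)-\pi j|\Big\}.
\end{align*}
Let $\chi=|z|^{-1/2}f(z)$ on the first two half-planes of $\Omega$, and $\chi=0$ on the third. By Proposition \ref{bands}(1), $\chi$ equals $z^{-1/2}$ on $\gamma_j$ and vanishes on the rest of $\p\Omega$ and near the points $0_i$. It is locally Lipschitz on $\overline\Omega$ away from the points $\infty_i$. At those points, $\chi$ and $\nabla\chi$ decay exponentially in the variable $\zeta$ while $\nabla h$ stays bounded, so Green's formula applies.

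Let $h_j$ be the value of $h$ on $\gamma_j$. The function $\chi^2(h-h_j)$ vanishes on $\p\Omega$, so its gradient is orthogonal to $\nabla h$ in $L^2(\Omega)$. With \eqref{osc}, this gives $\|\chi\nabla h\|\le2H\|\nabla\chi\|$. Therefore
\begin{align}\label{cacc}
\Big|\oint_{\gamma_j}\frac{\eta}{z}\Big|=\Big|\int_{\gamma_j}\chi^2\p_nh\,ds\Big|=\Big|\int_\Omega2\chi\nabla\chi\cdot\nabla h\Big|\le4H\|\nabla\chi\|^2.
\end{align}

\emph{The Dirichlet integral.} We have $|\arg(1-s)|\le8\log(1+|s|)$ for $s\notin[1,\infty)$. Hence \eqref{thouless} and \eqref{growth} give
\begin{align*}
\vartheta(z)\le8\big(q(-|z|)-L\big)\le8(L+M)|z|^{1/3}.
\end{align*}
Also $0<\re q\le L+(L+M)|z|^{1/3}$. On the support of $f$ we have $\vartheta\ge\pi(j-\frac12)$. It follows that $|z|\ge cj^3$ and $|z|\ge c|q|^3$ there.

The derivative $q'=\int(z-\lambda)^{-1}d\mu$ has imaginary part of constant sign in each half-plane. So $q$ is injective in each of them and may serve as the variable of integration. By conformal invariance,
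\begin{align*}
\|\nabla\chi\|^2\le2\int_\C\frac{|\nabla f|^2}{|z|}\,d^2z+\frac12\int_\C\frac{f^2}{|z|^3}\,d^2z
\le C\int_{|\im q-\pi j|<\pi/2}\frac{d^2q}{|q|^3}+\frac{C}{j^3}\le\frac{C}{j^2}.
\end{align*}
Inserting this into \eqref{cacc} completes the proof.
\end{proof}

\section{Time evolutions and Gram transformations}\label{time}
\subsection{Commuting flows}
Let $P=(p,w)$ with $p\ne0$ and $w$ simple, and write $\Pi_k=\Pi_k(P)$. For any chain, define
\begin{align}\label{field}
X_PR_k=\frac1p\big(\Pi_k+\Pi_k^\dagger-\Pi_{k-1}-\Pi_{k-1}^\dagger\big),\qquad
A_k(z)=\frac{z}{z-p}\Pi_k-\frac{z}{z+p}\Pi_k^\dagger.
\end{align}
Note that $X_{\sigma P}=-X_P$.

\begin{proposition}\label{lax}
We have
\begin{align}\label{laxeq}
X_PT_k=A_kT_k-T_kA_{k-1},\qquad X_P\Phi_k=[A_k,\Phi_k].
\end{align}
At a point of $\mathcal P_N$, let $\psi,\phi$ be Floquet solutions at $P,\sigma P$. Then $X_P$ is the (complex) tangent vector
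\begin{align}\label{xi}
\dot x_k=\xi(x_k),\qquad \dot m_k=-2m_k\overline{\xi'}(x_k),\qquad \xi=\frac{\psi\phi'-\psi'\phi}{\la\psi,\phi\ra},
\end{align}
and, in the sense of distributions,
\begin{align}\label{du}
X_Pu=\frac1{3p}\,\p_y(4-\p_y^2)\rho(y,P).
\end{align}
\end{proposition}
\begin{proof}
By \eqref{proj}, $\Pi_k-\Pi_{k-1}=p(\Pi_kR_k-R_k\Pi_{k-1})$, and therefore
\begin{align*}
\Pi_kT_k(z)-T_k(z)\Pi_{k-1}=-\frac{z-p}{p}(\Pi_k-\Pi_{k-1}).
\end{align*}
Combining this with the same identity at $\sigma P$ gives the first equation in \eqref{laxeq}. The second follows from $SA_{k+N}S^{-1}=A_k$.

The same identities give $X_PR_k=\Lambda_kR_k-R_k\Lambda_{k-1}$, where $\Lambda_k=\Pi_k-\Pi_k^\dagger$. The left side is self-adjoint. Averaging with the adjoint equation yields
\begin{align*}
X_PR_k=\tfrac12[\Lambda_k+\Lambda_{k-1},R_k],\qquad\text{which is induced by}\quad \dot v_k=\tfrac12(\Lambda_k+\Lambda_{k-1})v_k.
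\end{align*}
For $a,b\in\mathcal V$ and $g=ab'-a'b$, comparison of the value and the first two derivatives at $y$ shows that
\begin{align*}
(a\otimes b-b\otimes a)n_y=g(y)\,\p_yn_y-g'(y)\,n_y.
\end{align*}
On each interval, $\Pi_k=\psi\otimes\phi/\la\psi,\phi\ra$, and \eqref{xi} follows.

Between masses, $\rho$ is annihilated by $\mathcal B=\p_y(\p_y^2-1)(\p_y^2-4)$. By \eqref{field}, its analytic expression changes at $x_k$ by
\begin{align*}
\la n_y,(\Pi_k-\Pi_{k-1})n_y\ra=\frac p2\,X_P\Big(m_k\big(\cosh(y-x_k)-1\big)^2\Big).
\end{align*}
Since $\mathcal B\big((\cosh y-1)^2\,\mathbf 1_{y>0}\big)=6\delta_0$, we get $\mathcal B\rho=3p\,X_Pm$. Applying $(1-\p_y^2)^{-1}$ gives \eqref{du}.
\end{proof}

Formula \eqref{xi} extends to $p=0$. At $0_1$ we have $\psi=e^x$ and $\phi=e^{-x}$, so
\begin{align}\label{trans}
X_{0_1}=-\XT=-X_{0_3}.
\end{align}
Near $0_2$, write $\psi=1+pb+O(p^2)$ and $\phi=1-pb+O(p^2)$. Then $b'-b'''=m$ and $b'$ is periodic, so $b'=u$. Hence $\xi=2pu+O(p^2)$, and comparison with \eqref{ode} gives
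\begin{align}\label{dpfield}
X_P=2p\,\XD+O(p^2)\qquad\text{as }P\to0_2.
\end{align}

For $p<0$, let $X_p$ be the field belonging to the point $(p,w_1(p))$. By Proposition \ref{dom}, it is a real-analytic vector field on all of $\mathcal P_N$. Fix a configuration, and let $\mathcal I\subset\mathcal P_N$ be the set of configurations with the same polynomial $D$. They share the surface $\Sigma$.

\begin{proposition}\label{comm}
The fields $X_p$ commute, preserve $\mathcal I$, and are complete. There are $p_1,\dots,p_d<0$ and real meromorphic differentials $\omega_1,\dots,\omega_d$ on $\Sigma$, with at most simple poles at $0_1,0_3$ and no other poles, such that on $\mathcal I$
\begin{align}\label{basis}
\mathcal X:=X_P\frac{dz}{z}=\sum_{i=1}^d\omega_i\,X_{p_i}.
\end{align}
\end{proposition}
\begin{proof}
By \eqref{laxeq}, $D$ is conserved. By \eqref{trace}, $D$ fixes $M$ and the product of all masses and of all the factors $\cosh(x_{k+1}-x_k)-1$. So the masses and spacings are bounded above and below on $\mathcal I$, which is therefore compact modulo translations. The fields are translation invariant, hence complete.

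Let $X=X_p$ and $X'=X_{p'}$ with $p\ne p'$, and let $A_k,A_k'$ be their matrices in \eqref{field}. From \eqref{laxeq}, $X\Pi_k(Q)=[A_k(z_Q),\Pi_k(Q)]$ when $z_Q\neq\pm p$, and likewise for $X'$. The identity
\begin{align*}
\frac{z}{z-b}\,\frac{b}{b-a}+\frac{z}{z-a}\,\frac{a}{a-b}=\frac{z}{z-a}\,\frac{z}{z-b},
\end{align*}
used with $a=\pm p$ and $b=\pm p'$, then gives $XA_k'-X'A_k=[A_k,A_k']$. Substituting this into \eqref{laxeq} shows that $(XX'-X'X)T_k=0$.

Let $\mathcal H$ be the finite-dimensional space of differentials on $\Sigma$ whose only possible poles are simple ones at $0_1,0_3$. At a point of $\mathcal I$, every coordinate of $\mathcal X$ lies in $\mathcal H$. Indeed, $\Pi_k\,dz$ is holomorphic for finite $z$, formula \eqref{field} gives $X_P=O(1/z)$ at the points $\infty_i$, and \eqref{trans} and \eqref{dpfield} cover the points $0_i$. Choose $p_1,\dots,p_d$ on the negative axis of the first sheet so that evaluation at these points is an isomorphism $\mathcal H\to\C^d$. The dual basis, normalised by $dz/z$, is real and satisfies \eqref{basis}.
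\end{proof}

The fields $X_{p_i}$ thus generate a real-analytic action of $\R^d$ on $\mathcal I$. By \eqref{trans}--\eqref{basis}, this action contains the flows of $\XT$ and $\XD$. In particular, the solutions of \eqref{ode} exist for all time. It also contains the flows of
\begin{align*}
Y_j=\oint_{\gamma_j}\mathcal X,\qquad 1\le j\le N-1,
\end{align*}
where we set $Y_j=0$ if the $j$-th gap is closed.

\begin{corollary}\label{span}
At each point of $\mathcal I$, the vector $\XD$ is a real linear combination of $\XT,Y_1,\dots,Y_{N-1}$.
\end{corollary}
\begin{proof}
Let $\ell$ be a real covector that annihilates the latter vectors. By \eqref{trans}, $\ell(\mathcal X)$ is a holomorphic differential, real along $\p\Omega$. Its periods vanish on the $\gamma_j$, hence on the $\sigma\gamma_j$ by symmetry and on $\gamma_0$ by Cauchy's theorem. The imaginary part of its primitive in $\Omega$ is constant on each boundary curve and has no flux through it. By Green's formula, its Dirichlet integral is zero. So $\ell(\mathcal X)=0$, and \eqref{dpfield} gives $\ell(\XD)=0$.
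\end{proof}

\subsection{Gram transformations and closed orbits}
We now integrate the fields $X_P$ explicitly. Let $R$ be any chain and let $P=(p,w)$, with $p\neq0$ and $w$ simple. Write $a_k=a_k(P)$ and $\tau_k=K_k(P,P)$. If no $\tau_k$ vanishes, define $\tilde R=\mathcal G_PR$ by
\begin{align}\label{gram}
\tilde R_k=R_k+\frac{a_k\otimes a_k}{p^2\tau_k}-\frac{a_{k-1}\otimes a_{k-1}}{p^2\tau_{k-1}}.
\end{align}
This does not depend on the normalisation of the Floquet solution.

\begin{proposition}\label{dress}
$\tilde R$ is a chain with the same polynomial $D$ as $R$, and $\mathcal G_{\sigma P}\tilde R=R$. When $P$ varies and $R$ is fixed,
\begin{align}\label{flow}
d\tilde R=-X_P(\tilde R)\,\frac{dp}{p}.
\end{align}
\end{proposition}
\begin{proof}
By Proposition \ref{rankone}, $\tau_k=\tau_{k-1}-\psi_k^2$. This turns \eqref{gram} into
\begin{align*}
\tilde R_k=\frac{\tau_{k-1}}{\tau_k}\,\hat v_k\otimes\hat v_k,\qquad \hat v_k=v_k-\frac{\psi_k}{p\tau_{k-1}}a_{k-1}.
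\end{align*}
The vector $\hat v_k$ is the reflection of $v_k$ in $a_{k-1}^\perp$, so it is null. Periodicity is clear from \eqref{gram}. Hence $\tilde R$ is a chain.

Let $F_k=a_k\otimes a_k/\la a_k,a_k\ra$ and
\begin{align*}
G_k(z)=1-\frac{2z}{z+p}F_k,\qquad G_k(z)^{-1}=G_k(-z)=1-\frac{2z}{z-p}F_k.
\end{align*}
Then $G_k(p)a_k=0$. The residues of $G_kT_kG_{k-1}^{-1}$ at $z=p$ and $z=-p$ are multiples of $G_k(p)T_k(p)F_{k-1}$ and of the adjoint of $G_{k-1}(p)T_k(p)^{-1}F_k$. Both vanish by \eqref{rec}. So this product is a polynomial of degree at most one, and expansion at $z=0$ identifies it with $1-z\tilde R_k$. Consequently $\tilde\Phi_k=G_k\Phi_kG_k^{-1}$, and $D$ is preserved.

Drop the index $k$. Choose the Floquet vector $a(z)$ holomorphically near $P$, and put $a=a(p)$ and $b=\p_z\big(G(z)a(z)\big)|_{z=p}$. Write $\Pi=a(z)\otimes a^*(z)$ with $\la a^*(z),a(z)\ra=1$. Letting $z\to p$ in $G\Pi G^{-1}$ gives
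\begin{align}\label{newproj}
\tilde\Pi(P)=-2p\,\frac{b\otimes a}{\la a,a\ra}.
\end{align}
The range of $\tilde\Pi(\sigma P)=\tilde\Pi(P)^\dagger$ is therefore spanned by $a$. As $\tilde R_k=R_k+\frac2p(F_k-F_{k-1})$, replacing $p$ by $-p$ shows that $\mathcal G_{\sigma P}\tilde R=R$.

Finally, consider the rational function $W(z)=(\p_pG)G^{-1}$. It vanishes at $0$, is bounded at infinity, satisfies $W(-z)^\dagger=-W(z)$, and has poles only at $\pm p$. Differentiating $G(p)a(p)=0$ in $p$ gives $(\p_pG)|_{z=p}\,a=-b$. So the pole at $z=p$ is simple, with residue $-\tilde\Pi(P)$ by \eqref{newproj}. The function $-\tilde A(z)/p$ has all the same properties, hence $W=-\tilde A/p$. Now $\p_p\tilde T_k=W_k\tilde T_k-\tilde T_kW_{k-1}$, and \eqref{laxeq} gives \eqref{flow}.
\end{proof}

\begin{remark}
Let $a^i=a_k(P_i)$ and $K_{ij}=K_k(P_i,P_j)$ for generic points $P_1,\dots,P_n$. For $i,j\ge2$, the transformation $\mathcal G_{P_1}$ acts by
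\begin{align*}
\frac{a^i}{z_i}\mapsto\frac{a^i}{z_i}-\frac{K_{1i}}{K_{11}}\frac{a^1}{z_1},\qquad K_{ij}\mapsto K_{ij}-\frac{K_{i1}K_{1j}}{K_{11}}.
\end{align*}
Successive transformations thus perform the Gram--Schmidt process for the Cauchy pairing. After $n$ of them, $R_k$ becomes $R_k+C_k-C_{k-1}$ with $C_k=\sum_{i,j}(K^{-1})_{ij}\,a^i\otimes a^j/(z_iz_j)$. The denominator $\det K_k(P_i,P_j)$ is the periodic counterpart of the tau function in \cite{CLTY}.
\end{remark}

The transformed chain need not be a positive configuration. The next proof avoids this question by analytic continuation.

\begin{proposition}\label{closed}
The time one map of each $Y_j$ is the identity on $\mathcal I$.
\end{proposition}
\begin{proof}
Let $R\in\mathcal I$ and let the $j$-th gap be open. Floquet vectors can be chosen meromorphically on $\Sigma$. They are not identically null, because at $0_2$ they are constant functions. So there is a point $Q\in\gamma_j$, not a branch point, for which $R^0=\mathcal G_{\sigma Q}R$ is defined. The projectors of $R^0$ are conjugates of those of $R$ by rational matrices, so they too are meromorphic on $\Sigma$. By Proposition \ref{dress}, $P\mapsto\mathcal G_PR^0$ is a meromorphic map on $\Sigma$. It is regular at $Q$, takes the value $R$ there, and satisfies \eqref{flow} nearby.

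Let $P(s)$ be a real-analytic parametrisation of $\gamma_j$ with period $1$ and $P(0)=Q$. The curve
\begin{align*}
R(s)=\exp\Big(-\sum_{i=1}^d\Big(\int_Q^{P(s)}\omega_i\Big)X_{p_i}\Big)R,\qquad s\in\R,
\end{align*}
with the integrals taken along the parametrisation, is real-analytic and lies in $\mathcal I$. By \eqref{basis}, it also solves \eqref{flow} near $s=0$. By uniqueness for this holomorphic differential equation, $R(s)=\mathcal G_{P(s)}R^0$ for small $s$. By analytic continuation, the equality holds for all $s$. The right side has period $1$, so $\exp(-Y_j)R=R(1)=R$.
\end{proof}

\subsection{Almost periodicity of the solutions}
By a solution with non-negative momentum we mean a function $u\in C(\R;H^1(\T))$ that satisfies \eqref{dp} in the sense of distributions and has $u-u_{xx}\ge0$ at every time. Its mass $M=\int_\T u$ is constant. On the compact group $(\R/\Z)^{\mathbb N}$ we use the metric
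\begin{align*}
d(\theta,\theta')=\sum_{j\ge1}j^{-2}\operatorname{dist}(\theta_j-\theta_j',\Z).
\end{align*}

\begin{theorem}\label{main}
Let $m_0$ be a non-negative measure on $\T$ of mass $M>0$. The unique solution of \eqref{dp} with non-negative momentum and $u(\cdot,0)=(1-\p_x^2)^{-1}m_0$ has the form
\begin{align}\label{hull}
u(x,t)=U(x-\nu_0t;\,\nu_1t,\nu_2t,\dots),\qquad \nu_j\in\R,
\end{align}
where $U$ is a continuous function on $\T\times(\R/\Z)^{\mathbb N}$ that satisfies
\begin{align}\label{holder}
\|U(\cdot+a;\theta)-U(\cdot\,;\theta')\|_{H^1}\le C\big(|a|+d(\theta,\theta')\big)^{1/10}
\end{align}
with $C$ depending only on $L$ and $M$. In particular, $t\mapsto u(\cdot,t)$ is Bohr almost periodic with values in $H^s(\T)$ for every $s<3/2$.

If $m_0$ consists of $N$ atoms, then $U$ can be taken to depend only on $x$ and $\theta_1,\dots,\theta_{N-1}$. The solution is then quasi-periodic with at most $N$ frequencies.
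\end{theorem}
\begin{proof}
\emph{Stability.} For a non-negative momentum of mass $M$, both $u$ and $u_x$ are bounded by $C$, and the Fourier coefficients satisfy
\begin{align}\label{fourier}
|\hat u_l|\le C(1+|l|)^{-2},\qquad l\in\Z.
\end{align}
The difference $\delta=u-\tilde u$ of two solutions of mass $M$ obeys
\begin{align*}
\frac{d}{dt}\|\delta\|_{L^2}^2=-\frac12\int(u+\tilde u)_x\,\delta^2-3\int\delta\,\p_x(1-\p_x^2)^{-1}\big((u+\tilde u)\delta\big).
\end{align*}
Hence $\|\delta(t)\|_{L^2}\le e^{C|t|}\|\delta(0)\|_{L^2}$, which gives uniqueness. Choose finitely supported positive measures of mass $M$ that converge weakly to $m_0$. By \eqref{fourier} and this estimate, the corresponding peakon solutions $u^{(n)}$ converge in $H^1$, locally uniformly in time. Their limit is the solution $u$.

\emph{Peakons.} Let $m_0$ correspond to $R\in\mathcal P_N$. Let $U(\cdot\,;\theta)$ be the function $u$ of the configuration $\exp(\sum_{j<N}\theta_jY_j)R$. By Proposition \ref{closed}, it has period $1$ in each $\theta_j$. By Corollary \ref{span}, there are real numbers $\nu_j$ such that $\XD-\nu_0\XT-\sum_j\nu_jY_j$ vanishes at $R$. The flow of this field fixes $R$. Since all the flows commute,
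\begin{align*}
\exp(t\XD)R=\exp(t\nu_0\XT)\exp\Big(t\sum_j\nu_jY_j\Big)R,
\end{align*}
which is \eqref{hull}.

By \eqref{du},
\begin{align*}
\p_{\theta_j}U=\frac13\,\p_y(4-\p_y^2)\oint_{\gamma_j}\rho(y,P)\frac{dz}{z^2}.
\end{align*}
Proposition \ref{key} therefore gives $|\p_{\theta_j}\hat U_l|\le Cj^{-2}(1+|l|)^3$. Put $\epsilon=|a|+d(\theta,\theta')$. Together with \eqref{fourier}, this bounds the square of the left side of \eqref{holder} by
\begin{align*}
C\sum_{l\in\Z}(1+|l|)^2\min\big\{\epsilon^2(1+|l|)^6,\,(1+|l|)^{-4}\big\}\le C\epsilon^{1/5}.
\end{align*}

\emph{General measures.} Let $\mathbb K=\T\times(\R/\Z)^{\mathbb N}$. We have shown that
\begin{align*}
u^{(n)}(x,t)=U^{(n)}\big((x,0)+\iota_n(t)\big),
\end{align*}
where each $\iota_n:\R\to\mathbb K$ is a one-parameter subgroup. The functions $U^{(n)}$ are uniformly bounded and satisfy \eqref{holder} with one constant, so they are equicontinuous. For a character $e$ of $\mathbb K$, write $e(\iota_n(t))=\exp(\mathrm i\lambda_n(e)t)$. Each $\lambda_n$ is a homomorphism from the countable dual group to $\R$.

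Pass to a subsequence along which $U^{(n)}\to U^\infty$ uniformly and, for every $e$, either $\lambda_n(e)$ converges or $|\lambda_n(e)|\to\infty$. The characters of the first kind form a subgroup $\Gamma$. Since $\R$ is divisible, the limit homomorphism on $\Gamma$ extends to all characters. The extension defines a one-parameter subgroup $\iota(t)=(-\nu_0t,\nu_1t,\nu_2t,\dots)$.

For $g\in C(\mathbb K)$, let $g^\flat$ be the average of its translates over the annihilator of $\Gamma$. For fixed $x$,
\begin{align*}
g\big((x,0)+\iota_n(t)\big)\longrightarrow g^\flat\big((x,0)+\iota(t)\big)\qquad\text{weak-$*$ in }L^\infty(\R,dt).
\end{align*}
For characters this follows from the definition of $\Gamma$ and the Riemann--Lebesgue lemma, and for general $g$ it follows by uniform approximation. Taking $g=U^\infty$ gives \eqref{hull} with $U=(U^\infty)^\flat$, first for almost every $t$ and then for all $t$ by continuity. The bound \eqref{holder} survives uniform limits and averages of translates.

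Finally, a continuous function on a compact abelian group is Bohr almost periodic along any one-parameter subgroup. This proves almost periodicity in $H^1$. The bound \eqref{fourier} extends it to every $H^s$ with $s<3/2$.
\end{proof}

Because \eqref{holder} is uniform, the recurrence time can be bounded independently of the shape of the data.

\begin{corollary}
Let $u$ be as in Theorem \ref{main}. For every $0<\varepsilon<1$ and $t_0>0$, there is an integer $1\le r\le\exp(C\varepsilon^{-10})$ such that
\begin{align*}
\sup_{t\in\R}\|u(\cdot,t+rt_0)-u(\cdot,t)\|_{H^1}\le\varepsilon.
\end{align*}
\end{corollary}
\begin{proof}
Let $J$ be a positive integer. Divide $\T$ into $J$ equal arcs, and for $j\le J$ divide the $j$-th circle into $\lceil J^2/j^2\rceil$ equal arcs. This partitions $\mathbb K$ into at most $J2^J(J^J/J!)^2\le J(2e^2)^J$ cells. Each has diameter at most $(L+2)/J$ for the metric $|a|+d$. Take $J=\lceil C\varepsilon^{-10}\rceil$, apply the pigeonhole principle to the points $\iota(it_0)$ with $i=0,1,2,\dots$, and use \eqref{holder}.
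\end{proof}

\section{Concluding remarks}\label{end}
Theorem \ref{main} describes the dynamics of the periodic DP equation for all momenta of one sign, since the case $m\le0$ follows from the symmetry $u(x,t)\mapsto-u(x,-t)$. It also applies to the equation with linear dispersion,
\begin{align*}
m_t+um_x+3u_x(m+\kappa)=0,
\end{align*}
because $u(x-\kappa t,t)+\kappa$ then solves \eqref{dp}. Every periodic solution of this equation with $m+\kappa\ge0$ is therefore almost periodic in time. For $\kappa>0$, this includes all data that are small in $C^2$. By interpolation, a trajectory that is bounded in $H^r$ is almost periodic in $H^s$ for every $s<r$.

Some questions are not answered here. Our proof does not use an inverse spectral theorem, and we have not shown that the isospectral set of a general measure is a single torus. We make no claim that the exponent in \eqref{holder} is sharp. The spectral problems of the Novikov and Geng--Xue equations have a similar positive cyclic structure, and it would be interesting to know whether the Gram transformations and Proposition \ref{key} extend to them.

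\begin{thebibliography}{99}
\small
\bibitem{BK} A. Badanin and E. Korotyaev. Third-order operators with three-point conditions associated with Boussinesq's equation. \emph{Appl. Anal.}, 100, 2021.
\bibitem{BSS} R. Beals, D. H. Sattinger and J. Szmigielski. Periodic peakons and Calogero--Fran\c{c}oise flows. \emph{J. Inst. Math. Jussieu}, 4:1--27, 2005.
\bibitem{BGS} M. Bertola, M. Gekhtman and J. Szmigielski. Cauchy biorthogonal polynomials. \emph{J. Approx. Theory}, 162:832--867, 2010.
\bibitem{CLTY} X.-K. Chang, S.-H. Li, S. Tsujimoto and G.-F. Yu. Two-parameter generalisations of Cauchy bi-orthogonal polynomials and integrable lattices. arXiv preprint, July 2020.
\bibitem{CM} A. Constantin and H. P. McKean. A shallow water equation on the circle. \emph{Comm. Pure Appl. Math.}, 52:949--982, 1999.
\bibitem{DHH} A. Degasperis, D. D. Holm and A. N. W. Hone. A new integrable equation with peakon solutions. \emph{Theoret. Math. Phys.}, 133:1463--1474, 2002.
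\bibitem{DP} A. Degasperis and M. Procesi. Asymptotic integrability. In \emph{Symmetry and Perturbation Theory}, pages 23--37. World Scientific, 1999.
\bibitem{EH} C. J. Earle and R. S. Hamilton. A fixed point theorem for holomorphic mappings. \emph{Proc. Sympos. Pure Math.}, 16:61--65, 1970.
\bibitem{EK} J. Eckhardt and A. Kostenko. The inverse spectral problem for periodic conservative multi-peakon solutions of the Camassa--Holm equation. \emph{Int. Math. Res. Not.}, 2020:5126--5151.
\bibitem{ELY} J. Escher, Y. Liu and Z. Yin. Shock waves and blow-up phenomena for the periodic Degasperis--Procesi equation. \emph{Indiana Univ. Math. J.}, 56:87--117, 2007.
\bibitem{FGPa} R. Feola, F. Giuliani and S. Pasquali. On the integrability of Degasperis--Procesi equation: control of the Sobolev norms and Birkhoff resonances. \emph{J. Differential Equations}, 266:3390--3437, 2019.
\bibitem{FGPr} R. Feola, F. Giuliani and M. Procesi. Reducible KAM tori for the Degasperis--Procesi equation. \emph{Comm. Math. Phys.}, 377:1681--1759, 2020.
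\bibitem{FIT} A. Finkel, E. Isaacson and E. Trubowitz. An explicit solution of the inverse periodic problem for Hill's equation. \emph{SIAM J. Math. Anal.}, 18:46--53, 1987.
\bibitem{HZFQ} Y. Hou, P. Zhao, E. Fan and Z. Qiao. Algebro-geometric solutions for the Degasperis--Procesi hierarchy. \emph{SIAM J. Math. Anal.}, 45:1216--1266, 2013.
\bibitem{KO} R. Kenyon and A. Okounkov. Planar dimers and Harnack curves. \emph{Duke Math. J.}, 131:499--524, 2006.
\bibitem{LS} H. Lundmark and J. Szmigielski. Degasperis--Procesi peakons and the discrete cubic string. \emph{Int. Math. Res. Pap.}, 2005:53--116.
\bibitem{MO} V. A. Marchenko and I. V. Ostrovskii. A characterization of the spectrum of the Hill operator. \emph{Mat. Sb.}, 97:540--606, 1975.
\bibitem{McK} H. P. McKean. Boussinesq's equation on the circle. \emph{Comm. Pure Appl. Math.}, 34:599--691, 1981.
\bibitem{MT} H. P. McKean and E. Trubowitz. Hill's operator and hyperelliptic function theory in the presence of infinitely many branch points. \emph{Comm. Pure Appl. Math.}, 29:143--226, 1976.
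\bibitem{RS} A. G. Reyman and M. A. Semenov-Tian-Shansky. Reduction of Hamiltonian systems, affine Lie algebras and Lax equations. \emph{Invent. Math.}, 54:81--100, 1979.
\bibitem{Yin} Z. Yin. Global weak solutions for a new periodic integrable equation with peakon solutions. \emph{J. Funct. Anal.}, 212:182--194, 2004.
\bibitem{ZS} V. E. Zakharov and A. B. Shabat. Integration of nonlinear equations of mathematical physics by the method of inverse scattering. II. \emph{Funct. Anal. Appl.}, 13:166--174, 1979.
\end{thebibliography}

\end{document}
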